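\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Defi}[Thm]{Definition}
\newtheorem{Th}{Theorem}
\renewcommand{\theTh}{\Alph{Th}}
\newtheorem{Co}[Th]{Corollary}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\calf}{\mathcal{F}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\LT}{\mathsf{T}}
\newcommand{\pcom}{{}^\wedge_p}
\newcommand{\gen}[1]{\langle#1\rangle}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1: }}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Cotor}{Cotor}
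\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\newcommand{\incl}{\mathrm{incl}}

\title{The Steenrod problem for normal domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

A $p$-local compact group, in the sense of Broto, Levi and Oliver \cite{BLO1}, is an algebraic object whose classifying space resembles the $p$-completed classifying space of a compact Lie group. A basic problem is to recognize these spaces. In \cite{BLO2}, they were shown to include the $p$-completions of all connected spaces whose loop space has finite mod $p$ homology. Here we prove a recognition theorem whose only hypothesis is on the cohomology ring. We then use it to solve Steenrod's realization problem for normal domains at odd primes.

Steenrod asked which polynomial algebras are cohomology rings. This was answered by Notbohm \cite{No} at odd primes, and by Andersen and Grodal \cite{AG} in general. The work of Adams and Wilkerson \cite{AW} places the question in the larger class of normal domains, which contains the rings of invariants of all finite linear groups. When the group has order prime to $p$, its ring of invariants is realized by the construction of Clark and Ewing \cite{CE}. When the order is divisible by $p$ and the invariants are not polynomial, the theory of finite loop spaces no longer applies, and to our knowledge no criterion was available.

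Throughout the paper, $p$ is an odd prime and cohomology has coefficients in $\F_p$. A \emph{normal domain} is a connected, finitely generated, integrally closed graded domain over $\F_p$. It lies in even degrees. If $T\cong(\Z/p^\infty)^n$ is a discrete $p$-torus, we write
\[ H_T=H^*(BT)=\F_p[x_1,\dots,x_n],\qquad |x_i|=2. \]
For each finite group $W\le\Aut(T)$, the ring $H_T^W$ is a normal domain.

\begin{Th}\label{ThA}
If $X$ is a $p$-complete space and $H^*(X)$ is a normal domain, then $X$ is the classifying space of a $p$-local compact group.
\end{Th}

The proof (see Theorem \ref{ThmA}) is by induction on the order of the Weyl group. The mapping spaces from classifying spaces of abelian groups into $X$ again have normal cohomology. The extension theorem of \cite{BLO2} lets us pass from these centralizers to certain normalizers, and from the normalizers we obtain a saturated fusion system $\calf$ and a map $B\calf\to X$. If this map were not an equivalence, then $H^*(B\calf)$ would have a direct summand violating Symonds's regularity theorem \cite{Sy}.

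In the answer to the realization problem, the role of reflections is taken by the following groups. A \emph{root group} is a subgroup $R\le\Aut(T)$, isomorphic to $AGL_1(p)=C_p\rtimes C_{p-1}$, such that for $\sigma\in R$ of order $p$,
\[ [T,\sigma]\text{ has rank }p-1\qquad\text{and}\qquad C_T(R)=C_T(\sigma). \]
For example, $AGL_1(p)$ is a root group when it permutes $p$ of the coordinates of $(\Z/p^\infty)^n$. For $A\le T$, let $W_A$ be the pointwise stabilizer of $A$ in $W$.

\begin{Th}\label{ThB}
Let $H$ be an unstable algebra over the mod $p$ Steenrod algebra which is a normal domain. The following are equivalent.
\begin{enumerate}[\rm(1)]
\item $H$ is the cohomology of a space.
\item $H\cong H_T^W$ for a finite group $W\le\Aut(T)$ such that, for every $A\le T$, the root groups contained in $W_A$ generate a subgroup of index prime to $p$ in $W_A$.
\item $H\cong H_T^W$ for a finite group $W\le\Aut(T)$ with a subgroup $W_1\times\dots\times W_m$ of index prime to $p$, whose factors are permuted by $W$, such that the tori $T_i=[T,W_i]$ generate their direct product and each $(T_i,W_i)$ is of one of the following types:
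\begin{enumerate}[\rm(i)]
\item $\Sigma_k$ acting on the discrete torus of $SU(k)$, with $k\ge2p$;
\item the reflection group $G(l,l,k)$ acting on $(\Z/p^\infty)^k$, with $k\ge2p$, $l\ge2$ and $l\mid p-1$;
\item $p^2\nmid|W_i|$, and $W_i$ contains a root group.
\end{enumerate}
\end{enumerate}
\end{Th}

Groups of type (iii) need not contain any reflections. The associated fusion systems have a torus of index $p$; such systems, many of them exotic, were studied by Gonz\'alez, Lozano and Ruiz \cite{GLR} and by Oliver and Ruiz \cite{OR}. For permutation groups, the criterion takes a simple form.

\begin{Co}\label{CorC}
For $W\le\Sigma_n$, the unstable algebra $\F_p[x_1,\dots,x_n]^W$ is the cohomology of a space if and only if the copies of $AGL_1(p)$ in $W$ which move only $p$ points generate a subgroup of index prime to $p$.
\end{Co}

\begin{proof}
Suppose the algebra is realizable, and write it as in Theorem \ref{ThB}(2). By \cite{AW}, a ring of invariants determines the representation from which it comes. So we may identify the group in (2) with $W$, and the $p$-torsion subgroup $V\le T$ with the permutation module. If $R$ is a root group, then $C_V(R)=C_V(\sigma)$ has dimension at least $n-p+1$. Hence $\sigma$ is a $p$-cycle and $R$ fixes the other points.

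Conversely, let $W$ permute the coordinates of $T=(\Z/p^\infty)^n$. The subgroup in question is a product of groups $W_i$, one for each nontrivial orbit, and these are primitive. By Jordan's theorem, $W_i$ is the full symmetric group if its degree is at least $p+3$. Otherwise $p^2\nmid|W_i|$. So (3) holds.
\end{proof}

Thus the invariants of the alternating group $A_n$ are realizable exactly when $n<p$, while those of $PGL_2(p)$ on $p+1$ points are always realizable.

Section 1 lists the results we quote. Centralizers are computed in Section 2, and saturation is proved in Section 3. Section 4 contains the regularity argument, and Theorem \ref{ThA} is deduced in Section 5. Root groups are constructed in Section 6, and Theorem \ref{ThB} is proved in Section 7. The implication $(2)\Rightarrow(3)$ needs a result on linear groups, proved in the appendix using the classification of finite simple groups. We do not treat the prime $2$, or the uniqueness of the realizing spaces.

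\textbf{Notation: } Terminology for fusion systems, and the numbering of results in \cite{BLO2}, follow the arXiv version of that paper. The order of a discrete $p$-toral group $P$ is the pair $(\mathrm{rk}(P),|P/P_0|)$, ordered lexicographically. A space has \emph{finite $p$-type} if it has finitely many components, each $p$-complete, with finite fundamental group and cohomology of finite type. A component of a mapping space is labelled by a map in it, or by a homomorphism inducing that map.

\section{Background on fusion systems and mapping spaces}

Let $S$ be a discrete $p$-toral group. A map $f\colon BS\to X$ defines a fusion system $\calf_f$ over $S$, whose morphisms are the monomorphisms $\varphi\colon P\to Q$ such that $f|_{BQ}\circ B\varphi\simeq f|_{BP}$. In a saturated fusion system $\calf$, a subgroup $E$ is \emph{essential} if it is centric and fully normalized and $\Out_\calf(E)$ has a strongly $p$-embedded subgroup. By \cite{LL}, $\calf$ has a unique centric linking system $\mathcal L$. We write $B\calf=|\mathcal L|\pcom$, and call the natural map $\theta\colon BS\to B\calf$ the \emph{Sylow map}.

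\begin{Thm}\label{known}
Let $\calf$ be a saturated fusion system over $S$, and let $Q$ be a discrete $p$-toral group.
\begin{enumerate}[\rm(a)]
\item There are finitely many conjugacy classes of essential subgroups. Each morphism is a composite of restrictions of automorphisms of $S$ and of essential subgroups \cite[\S3]{BLO1}, \cite[Proposition 1.3]{OR}.
\item Each map $BQ\to B\calf$ is homotopic to $\theta\circ B\rho$ for some $\rho\in\Hom(Q,S)$, unique up to composition with a morphism in $\calf$. Also, $\calf=\calf_\theta$ \cite[Theorem 6.3]{BLO1}.
\item If $\rho(Q)$ is fully centralized, then the natural map $BC_\calf(\rho(Q))\to\Map(BQ,B\calf)_\rho$ is an equivalence \cite{Go}. In particular, $\Map(BP,B\calf)_\incl\simeq BZ(P)\pcom$ when $P$ is centric.
\item $B\calf$ has finite $p$-type. Its cohomology is the ring of $\calf$-stable elements in $H^*(BS)$ \cite{Go}, and is a direct summand of $H^*(BS)$ as an $H^*(B\calf)$-module \cite{BCHV}.
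\item $|\mathcal L|$ is a homotopy colimit of spaces equivalent to $BP$, over the orbit category of centric subgroups $P$. Over this category, $\lim^{j+1}\pi_j(BZ(P)\pcom)=0$ for all $j\ge1$.
\end{enumerate}
\end{Thm}

In (e), only $\pi_1=Z(P)/Z(P)_0$ and $\pi_2$ can be nonzero. The functors $Z(P)_0$ and $\pi_2$ have no higher limits \cite[\S5]{BLO1}, and $\lim^2Z(P)=0$ by \cite{LL}.

\begin{Thm}[{\cite[Theorems 5.4 and 7.3]{BLO2}}]\label{ext}
Let $X\to Y$ be a regular covering with finite group $G$, where $X$ is the classifying space of a $p$-local compact group over $S$. Then $Y\pcom$ is the classifying space of a $p$-local compact group over a group containing $S$ with index $|G|_p$.
\end{Thm}

For an elementary abelian $p$-group $E$, let $\LT_E$ be Lannes's functor, and let $\Fix$ be its equivariant version. Both are exact.

\begin{Thm}[{\cite[Chapters 3 and 4]{La}}]\label{lannes}
Let $Y$ be a connected space of finite $p$-type.
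\begin{enumerate}[\rm(a)]
\item If $\LT_EH^*(Y)$ has finite type and vanishes in degree one, then $\Map(BE,Y)$ has finite $p$-type. Whenever $\Map(BE,Y)$ has finite $p$-type, its cohomology is $\LT_EH^*(Y)$.
\item If $E$ acts on $Y$, and $\Fix H^*(Y_{hE})$ has finite type and vanishes in degree one, then $Y^{hE}$ has finite $p$-type and cohomology $\Fix H^*(Y_{hE})$.
\end{enumerate}
\end{Thm}

The second statement in (a) needs no hypothesis on $\LT_EH^*(Y)$. Indeed, write $Y$ as the limit of a tower of spaces $Y_k$ with finitely many homotopy groups, all finite $p$-groups. Then $\LT_EH^*(Y)$ is the colimit of the cohomology of the tower $\Map(BE,Y_k)$. For such a tower, this colimit is the cohomology of the limit when the limit has finite $p$-type, by induction on Postnikov stages.

Finally, let $J$ be a finitely generated graded module over a connected noetherian algebra. If $J$ is finite over a polynomial algebra $\Lambda=\F_p[\zeta_1,\dots,\zeta_z]$ mapping to that algebra, then its \emph{regularity} is
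\begin{equation}\label{e:reg}
\reg J=\max\{\,j-i\mid \Tor_i^\Lambda(\F_p,J)_j\ne0\,\}-\textstyle\sum_k(|\zeta_k|-1).
\end{equation}
This is independent of $\Lambda$ \cite[\S1]{Sy}, and does not increase on passing to a direct summand.

\begin{Thm}[Symonds]\label{symonds}
If $S$ is discrete $p$-toral of rank $n$, then $\reg H^*(BS)\le-n$.
\end{Thm}

\begin{proof}
By \cite[Theorem 0.1]{Sy}, $\reg H^*(BG)\le-\dim G$ for each compact Lie group $G$. Set $\pi=S/S_0$. The algebra $\Q\pi$ is a product of matrix algebras over $p$-power cyclotomic fields, and these remain fields over $\Q_p$. Hence $S_0\cong L\otimes\Z/p^\infty$ for some $\Z\pi$-lattice $L$. Enlarging $S_0$ to $L\otimes\mathbb R/\Z$ embeds $S$ in a compact Lie group of dimension $n$ with the same mod $p$ cohomology.
\end{proof}

\section{Centralizers of abelian subgroups}

\begin{Defi}
Let $T$ be a discrete $p$-torus and $W\le\Aut(T)$ a finite group. A \emph{realization} of $(T,W)$ is a $p$-complete space $X$ with a map $i\colon BT\to X$, such that $i\circ Bw\simeq i$ for all $w\in W$, and $i^*$ is an isomorphism from $H^*(X)$ onto $H_T^W$.
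\end{Defi}

A $p$-complete space with normal cohomology is simply connected and has finite $p$-type. The next result is essentially due to Dwyer, Miller and Wilkerson \cite{DMW}.

\begin{Prop}\label{torus}
If $X$ is $p$-complete and $H^*(X)$ is a normal domain, then $X$ is a realization of some pair $(T,W)$.
\end{Prop}

\begin{proof}
By \cite{AW} and \cite{Wi}, $H^*(X)\cong P^W$, where $P=\F_p[x_1^{q_1},\dots,x_n^{q_n}]$, each $q_j$ is a power of $p$, and $W\le GL(V)$ for $V=(\Z/p)^n$. The component of $\LT_VH^*(X)$ at the inclusion into $H^*(BV)$ is $P$. So by Theorem \ref{lannes}(a), the corresponding component $B$ of $\Map(BV,X)$ has cohomology $P$. By \cite{DW}, $B$ classifies a connected $p$-compact group, whose Weyl group is a $p$-adic reflection group of order $\prod q_j$. Since $p$ is odd, reflections have order prime to $p$, and so all $q_j=1$. Thus $B\simeq BT\pcom$ for a torus $T$. The group $W$ acts on $B$ through $BV$, and evaluation $B\to X$ is $W$-invariant and induces the inclusion $P^W\subseteq P$.
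\end{proof}

\begin{Prop}\label{abel}
Let $X$ be a realization of $(T,W)$, and let $A$ be an abelian discrete $p$-toral group. Then $a\mapsto i\circ Ba$ defines a bijection $\Hom(A,T)/W\cong[BA,X]$. For each $a$, the map
\[ BT\pcom\simeq\Map(BA,BT\pcom)_a\longrightarrow\Map(BA,X)_a \]
makes $\Map(BA,X)_a$ a realization of $(T,W_{a(A)})$.
\end{Prop}

\begin{proof}
First let $A$ be finite, and argue by induction. Choose $A'<A$ of index $p$, and set $C=A/A'$. With $BA'=EA/A'$, we have $\Map(BA,X)\simeq\Map(BA',X)^{hC}$, and $C$ preserves each component of $\Map(BA',X)$. Fix $a'\in\Hom(A',T)$, and set
\[ W'=W_{a'(A')},\qquad B=\Map(BA',BT\pcom)_{a'},\qquad Y=\Map(BA',X)_{a'}. \]
The map $B\to Y$ is $C$-equivariant, and is $W'$-invariant up to $C$-equivariant homotopy. Since $a'$ extends to $A$, we have $B_{hC}\simeq BC\times BT\pcom$.

The Serre spectral sequence of $Y_{hC}\to BC$ has $E_2$-term $H^*(BC)\otimes H_T^{W'}$. This injects into the $E_2$-term for $B_{hC}$, so both spectral sequences collapse, and $H^*(Y_{hC})$ injects into $H^*(B_{hC})^{W'}$. The associated graded of the latter is contained in $H^*(BC)\otimes H_T^{W'}$, so the injection is an isomorphism. By exactness,
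\[ \Fix H^*(Y_{hC})\cong H^*(B^{hC})^{W'}\cong\Bigl(\prod_aH_T\Bigr)^{W'}\cong\prod_{[a]}H_T^{W_{a(A)}}, \]
where $a$ runs over the extensions of $a'$, and $[a]$ over their $W'$-orbits. Theorem \ref{lannes}(b) now finishes the induction.

In general, $A$ is an increasing union of finite groups $A_k$. Since $W$ is finite, $\Hom(A,T)/W=\lim\Hom(A_k,T)/W$. For each $a$, the groups $W_{a(A_k)}$ are eventually constant, and hence so is the tower of spaces $\Map(BA_k,X)_a$. Its homotopy limit is $\Map(BA,X)_a$.
\end{proof}

From here to the end of Section 5, $X$ is a realization of $(T,W)$, $n$ is the rank of $T$, and
\[ Z=C_T(W),\qquad X_A=\Map(BA,X)_\incl\quad(A\le T). \]
By Proposition \ref{abel}, evaluation $\Map(BA,X)_a\to X$ is an equivalence when $a(A)\le Z$. The case $a=1$ and Zabrodsky's lemma give the following fact.
\begin{itemize}
\item[(Z)] If $Q\to\bar Q$ is a surjection of discrete $p$-toral groups with abelian kernel, then $\Map(B\bar Q,X)\to\Map(BQ,X)$ is an equivalence onto a union of components.
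\end{itemize}

The group $W$ acts on $X_T\simeq BT\pcom$, and evaluation extends to $(X_T)_{hW}\to X$. The fibration $(X_T)_{hW}\to BW$ is classified by an element of $H^3(W;\pi_2(X_T))\cong H^2(W;T)$. So it is the fibrewise completion of $BN\to BW$ for an extension $N$ of $W$ by $T$. Let $S\le N$ be the preimage of a Sylow $p$-subgroup of $W$, let $f\colon BS\to X$ be the resulting map, and set $\calf=\calf_f$. Then $f|_{BT}\simeq i$, $C_S(T)=T$, and $\Aut_\calf(T)=W$.

\begin{Lem}\label{toral}
\begin{enumerate}[\rm(a)]
\item Each abelian subgroup of $S$ is $\calf$-conjugate to a subgroup of $T$. The kernel of a homomorphism $\rho\colon Q\to S$ from a discrete $p$-toral group depends only on the homotopy class of $f\circ B\rho$.
\item Each $\varphi\in\Hom_\calf(Q,S)$ extends in $\calf$ to a morphism on $QZ$ which is the identity on $Z$.
\end{enumerate}
\end{Lem}

\begin{proof}
\textbf{(a) } For abelian $A\le S$, we have $f|_{BA}\simeq i\circ Ba$ for some $a\colon A\to T$. Both statements follow once we know that $a$ is always injective; that is, that $f$ is essential on $B\gen x$ for each $x\ne1$. For $x\in T$, this holds by Proposition \ref{abel}. Suppose $f$ is null on $B\gen x$, with $x\notin T$. Since $x$ has a nontrivial fixed point on $T/C_T(x)$, there is $t\in T$ such that $txt^{-1}=xz$ with $1\ne z\in C_T(x)$. Then $f$ is also null on $B\gen{xz}$. So the homomorphism $\gen{x,z}\to T$ which represents $f$ is trivial. This is impossible, since $z\in T$.

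\textbf{(b) } Since $X_Z\simeq X$, a map $BQ\to X$ extends uniquely up to homotopy to a map on $BQ\times BZ$ which restricts to $i$ on $BZ$. So the homomorphisms $(x,z)\mapsto xz$ and $(x,z)\mapsto\varphi(x)z$ induce homotopic maps to $X$. They have the same kernel by (a), and the claim follows from (Z).
\end{proof}

\section{The fusion system of a realization}

In this section, we assume that $W\ne1$, and make the following inductive hypothesis.
\begin{itemize}
\item[$(*)$] For each $A\le T$ with $A\nleq Z$, $X_A$ is the classifying space of a $p$-local compact group over a group of order $(n,|W_A|_p)$.
\end{itemize}

Let $A\le S$ be abelian, and let $K\le\Aut(A)$ be a finite abelian $p$-group. Write $S_A^K$ for the group of elements of $N_S(A)$ which act on $A$ through $K$. Let $X_A^K$ be the component of $\Map(BA,X)_{hK}$ containing $f|_{BA}$. Evaluation at the base point gives a map $X_A^K\to X$.

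For $\rho\colon Q\to K$, the space of lifts of $B\rho$ to $\Map(BA,X)_{hK}$ is
\begin{equation}\label{e:lifts}
\Map(BA,X)^{hQ}\simeq\Map(B(A\rtimes_\rho Q),X).
\end{equation}
So the multiplication $\mu\colon A\rtimes S_A^K\to S$ defines a lift $f_A^K\colon BS_A^K\to X_A^K$ of $f$.

\begin{Lem}\label{lifts}
Let $\psi\colon A\to A'$ be an isomorphism in $\calf$, set $K'=\psi K\psi^{-1}$, and use $\psi$ to identify $X_A^K$ with $X_{A'}^{K'}$. Assume $A\le Q\le S_A^K$.
\begin{enumerate}[\rm(a)]
\item A homomorphism $\varphi\colon Q\to S_{A'}^{K'}$ satisfies $f_{A'}^{K'}\circ B\varphi\simeq f_A^K|_{BQ}$ if and only if $\varphi$ is in $\calf$ and $\varphi|_A\in K'\psi$.
\item Evaluation induces an equivalence $\Map(BQ,X_A^K)_{f_A^K}\to\Map(BQ,X)_f$.
\end{enumerate}
\end{Lem}

\begin{proof}
\textbf{(a) } By \eqref{e:lifts}, the two maps are homotopic exactly when, for some $\alpha\in K'$, the formula $\mu'(x,y)=\alpha\psi(x)\varphi(y)$ defines a homomorphism $A\rtimes Q\to S$ with $f\circ B\mu'\simeq f\circ B\mu$. Suppose this holds. Restriction to $Q$ and Lemma \ref{toral}(a) show that $\varphi$ is in $\calf$. By the same lemma, $\mu'$ kills $(x,x^{-1})$ for $x\in A$, so $\varphi|_A=\alpha\psi$. Conversely, if $\varphi$ is in $\calf$ and $\varphi|_A=\alpha\psi$, then $\mu'=\varphi\mu$ has the required property.

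\textbf{(b) } Consider the fibration $\Map(BQ,\Map(BA,X)_{hK})\to\Map(BQ,BK)$. Each component of the base is equivalent to $BK$, and the fibre is \eqref{e:lifts}. By the argument in (a), the component of $f\circ B\mu$ in the fibre has trivial stabilizer in $K$. It is thus equivalent to $\Map(BQ,X_A^K)_{f_A^K}$. By (Z), it is also equivalent to $\Map(BQ,X)_f$, via restriction to $Q$.
\end{proof}

For $A\le T$, let $W_A^K$ be the group of elements of $N_W(A)$ which act on $A$ through $K$. Call $(A,K)$ \emph{standard} if $A\le T$, $A\nleq Z$, and $S_A^K/T$ is a Sylow $p$-subgroup of $W_A^K$. By Lemma \ref{toral} and Sylow's theorem in $W$, each pair $(A,K)$ with $A\nleq Z$ is $\calf$-conjugate to a standard pair.

\begin{Lem}\label{sylow}
If $(A,K)$ is standard, then $X_A^K$ is the classifying space of a saturated fusion system $\calf_A^K$ over $S_A^K$, with Sylow map $f_A^K$.
\end{Lem}

\begin{proof}
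The map $X_A\to X_A^K$ is a regular covering, whose group is the $p$-group $W_A^K/W_A$. Hence $X_A^K$ is $p$-complete. By $(*)$ and Theorem \ref{ext}, it is the classifying space of a saturated fusion system over a group $S'$ of order $(n,|W_A^K|_p)$. By Theorem \ref{known}(b), $f_A^K$ is induced by a homomorphism $S_A^K\to S'$. This is injective by Lemma \ref{toral}(a), and is bijective since the two groups have the same order.
\end{proof}

The next proof adapts the saturation criterion of Levi and Oliver \cite[Proposition 1.1]{LO}. We apply it to elements of order $p$ in $S/Z$ instead of $S$.

\begin{Prop}\label{sat}
The fusion system $\calf$ is saturated. For each $\calf$-centric $P\le S$, the natural map $BZ(P)\pcom\to\Map(BP,X)_f$ is an equivalence.
\end{Prop}

\begin{proof}
Since $X$ has finite $p$-type, two maps into $X$ which are homotopic on all finite subcomplexes are homotopic. This gives the continuity axiom (III). By \cite[Corollary 1.8]{BLO2}, it remains for saturation to show that each $P\le S$ is conjugate to a fully automized and receptive subgroup.

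\step{Step 1} Let $Z<A\le S$ with $|A/Z|=p$. Then $A$ is abelian. For such $A$, we always take $K\cong\Hom(A/Z,Z)$ to be the group of automorphisms which are trivial on $Z$ and on $A/Z$. Thus $S_A^K=C_S(A/Z)$. By Lemmas \ref{lifts}(a) and \ref{sylow} and Theorem \ref{known}(b), the following hold when $(A,K)$ is standard.
\begin{enumerate}[\rm(i)]
\item On subgroups containing $A$, the morphisms of $\calf_A^K$ are those morphisms of $\calf$ which normalize $A$ and centralize $A/Z$.
\item For each isomorphism $\psi\colon A_1\to A$ in $\calf$, there is a morphism $C_S(A_1/Z)\to C_S(A/Z)$ in $\calf$ whose restriction to $A_1$ lies in $K\psi$.
\end{enumerate}

\step{Step 2} Assume $P>Z$. The group $\Aut_\calf(P)$ acts on the nontrivial finite group $\Omega_1(Z(P/Z))$. By (i) and (ii), the stabilizer of a nontrivial element is an automorphism group in a saturated fusion system. So $\Aut_\calf(P)$ contains a discrete $p$-torus of finite index, and has Sylow $p$-subgroups. Choose $A/Z\le Z(P/Z)$ of order $p$ centralized by one of them.

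By (ii), after conjugating $P$, we may assume that $(A,K)$ is standard. Conjugating again, we may assume that $P$ is fully automized and receptive in $\calf_A^K$. By (i), $\Aut_{\calf_A^K}(P)$ has index prime to $p$ in $\Aut_\calf(P)$. Hence $P$ is fully automized in $\calf$, and $\Aut_S(P)$ centralizes $A/Z$.

Let $\varphi\colon Q\to P$ be an isomorphism in $\calf$, and set $A_1=\varphi^{-1}(A)$. Then $N_\varphi\le C_S(A_1/Z)$. Let $\chi$ be the morphism given by (ii) for $\varphi|_{A_1}$. By (i), $\varphi\chi^{-1}\colon\chi(Q)\to P$ is in $\calf_A^K$, and so it extends to $\chi(N_\varphi)$. Thus $\varphi$ extends to $N_\varphi$, and $P$ is receptive.

\step{Step 3} Let $P$ be arbitrary. By Step 2, or by Lemma \ref{toral}(b) if $P\le Z$, we may assume that $PZ$ is fully automized and receptive. By Lemma \ref{toral}(b), $\Aut_\calf(P)$ is identified with the stabilizer of $P$ in $\Aut_\calf(PZ)$. After moving $P$ by an element of $\Aut_\calf(PZ)$, a Sylow $p$-subgroup of this stabilizer lies in $\Aut_S(PZ)$, and $P$ is fully automized. Each isomorphism $\varphi\colon Q\to P$ extends to $\hat\varphi\colon QZ\to PZ$, and $N_\varphi\le N_{\hat\varphi}$. So $P$ is receptive.

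Finally, a centric subgroup $P$ properly contains $Z$. When it is placed as in Step 2, it is centric in $\calf_A^K$. The last statement now follows from Lemma \ref{lifts}(b) and Theorem \ref{known}(c).
\end{proof}

\section{A comparison theorem}

\begin{Prop}\label{compare}
Assume that $W\ne1$, that $\calf$ is saturated, and that $f$ extends to a map $g\colon B\calf\to X$. Assume also that $g$ induces an equivalence $\Map(BA,B\calf)_\incl\to X_A$ for each $A\le T$ with $A\nleq Z$. Then $g$ is an equivalence.
\end{Prop}

\begin{proof}
Set $X'=B\calf$ and $H=H^*(X)$. By Lemma \ref{toral}(a) and Theorem \ref{known}(b), $g$ induces a bijection $[BA,X']\cong[BA,X]$ for each abelian discrete $p$-toral group $A$. Every element of $S$ is conjugate into the divisible group $T$. So $H^1(X')=0$, and $X'$ is simply connected.

Restriction to $BT$ is a retraction of $H^*(X')$ onto $H$. Let $J$ be its kernel. Then $H^*(X')=H\oplus J$ and $H^*(X,X')\cong\Sigma J$. The cohomology of each elementary abelian subgroup of $S$ is finite over $H$, so $H^*(BS)$ is finite over $H$ by Quillen's $F$-isomorphism theorem. By Theorems \ref{known}(d) and \ref{symonds}, $J$ is a finitely generated $H$-module with
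\begin{equation}\label{e:upper}
\reg J\le-n.
\end{equation}

Let $G$ be a topological abelian group equivalent to $BZ\pcom$, and set $\calo=H^*(G)$. Replace $X$ and $X'$ by the equivalent spaces $\Map(G,X)_\incl$ and $\Map(G,X')_\incl$. Then $G$ acts on both, and $g$ is equivariant. Set
\[ Y=X_{hG},\qquad Y'=X'_{hG},\qquad M=H^*(Y,Y'). \]
The spaces $Y$ and $Y'$ are simply connected and have finite $p$-type. It suffices to prove that $M=0$.

\step{Step 1} Let $I$ be the kernel of the restriction $H\to\calo$. We claim that a power of $I$ annihilates $J$. By \cite[Part I, \S4]{HLS}, for large $d$, the finitely generated unstable $H$-module $J$ embeds in
\[ \prod_EH^*(BE)\otimes(\LT_E(J)_\incl)^{<d}. \]
Here $E$ runs over the elementary abelian subgroups of $T$, and $(-)^{<d}$ denotes truncation. The hypothesis and Theorem \ref{lannes}(a) show that $\LT_E(J)_\incl=0$ unless $E\le Z$. If $E\le Z$, then $I$ raises degree in the second tensor factor. Hence $I^dJ=0$.

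\step{Step 2} We next show that $M$ is finitely generated over a finitely generated subalgebra of $H^*(BG)$. As in \cite{BH}, we use the coaction of $\calo$ on $H$ and on $\Sigma J$.

The Hopf algebra $\calo$ is the tensor product of an exterior algebra and a polynomial algebra $\F_p[y_1,\dots,y_z]$, on primitive generators of degrees $1$ and $2$. The image $D=H/I$ is a subalgebra and subcomodule of $\calo$, hence a Hopf subalgebra. It lies in $\F_p[y_1,\dots,y_z]$, which is finite over it. So after a linear change of variables, $D=\F_p[y_1^{q_1},\dots,y_z^{q_z}]$, where the $q_j$ are powers of $p$.

Each quotient $I^jJ/I^{j+1}J$ is a finitely generated $D$-module with a compatible coaction. In such a module, a nonzero element of least degree is primitive. It generates a copy of $D$, since each nonzero subcomodule of $D$ contains $1$. By noetherian induction and Step 1, the comodule $\Sigma J$ has a finite filtration whose quotients are suspensions of $D$.

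By change of rings, $\Cotor^\calo(\F_p,D)\cong\Cotor^{\calo/\!/D}(\F_p,\F_p)$. This is a finitely generated algebra. It is a quotient of $\Cotor^\calo(\F_p,\F_p)$, since the algebra dual to $\calo/\!/D$ is a tensor factor of the algebra dual to $\calo$. Now consider the Rothenberg--Steenrod spectral sequence
\[ \Cotor^\calo(\F_p,\Sigma J)\Longrightarrow M. \]
It is a module over the spectral sequence $\Cotor^\calo(\F_p,\F_p)\Rightarrow H^*(BG)$, which collapses by Cartan's computation of the cohomology of Eilenberg--Mac\,Lane spaces. So its $E_2$-term is finitely generated over an algebra generated by finitely many permanent cycles, and the claim follows.

\step{Step 3} We show that $M$ is finite dimensional. Set $C=\Z/p$. A class $\xi\in[BC,BG]=H^2(C;Z)$ defines an abelian extension $Z\to A\to C$, and the principal $G$-bundle classified by $\xi$ has total space $BA\pcom$. Since $X$ is a component of $\Map(G,X)$, the fibre of $\Map(BC,Y)\to\Map(BC,BG)$ over $\xi$ is the union of the components $\Map(BA,X)_a$ with $a|_Z=\incl$. The same holds for $Y'$. In particular, $\Map(BC,Y)$ and $\Map(BC,Y')$ have finite $p$-type.

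If $a(A)\le Z$, then $\xi=0$ and $a$ is a retraction. The retractions are permuted simply transitively by $\pi_1(\Map(BC,BG)_0)=\Hom(C,Z)$, and the universal cover of $\Map(BC,BG)_0$ is equivalent to $BG$. So they account for the component of the constant maps in $\Map(BC,Y)$, and this component is equivalent to $Y$. Again, the same holds for $Y'$. Every other $a$ is injective with image not in $Z$. By hypothesis, $\Map(BC,Y')\to\Map(BC,Y)$ is therefore an equivalence on the remaining components.

By Theorem \ref{lannes}(a) and exactness, $\LT_CM=M$. Hence $M$ is locally finite over the Steenrod algebra \cite[Theorem 6.2.1]{Sc}. Fix $b\in H^{2e}(BG)$ with $e>0$, and $m\in M$. For large $k$, the Cartan formula gives $P^{ep^k}(b^{p^k}m)=b^{p^{k+1}}m$. By local finiteness, these elements are eventually zero. Together with Step 2, this shows that $M$ is finite dimensional.

\step{Step 4} Suppose $M\ne0$, and let $r\ge1$ be its top degree. We use a Koszul complex argument of the kind introduced in \cite{BC}. Choose $\zeta_j\in H$ restricting to $y_j^{q_j}$, and set $\Lambda=\F_p[\zeta_1,\dots,\zeta_z]$. By Step 1, $J$ is finite over $\Lambda$. If $s$ is the rank of the identity component of $Z$, then $\calo/(\zeta_1,\dots,\zeta_z)$ has top degree
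\[ t=\textstyle\sum_j(|\zeta_j|-1)-s. \]

The cochains on the fibres of $X\to Y$ form a local system of $E_\infty$-algebras over $Y$. Let $\mathcal K$ be the tensor product, over this local system, of the cones of multiplication by the $\zeta_j$. Its fibre has cohomology $\calo/(\zeta_1,\dots,\zeta_z)$. In the Serre spectral sequence for $H^*(Y,Y';\mathcal K)$, the corner term of bidegree $(r,t)$ is nonzero and survives. On the other hand, the Koszul filtration gives a spectral sequence from $\Tor^\Lambda(\F_p,\Sigma J)$ to $H^*(Y,Y';\mathcal K)$, in which $\Tor_i(\F_p,\Sigma J)_j$ contributes to degree $j-i$. By \eqref{e:reg}, $\reg\Sigma J\ge r-s$, and so $\reg J\ge-s$. Since $W\ne1$, we have $s<n$. This contradicts \eqref{e:upper}.
\end{proof}

\section{The proof of Theorem A}

By Proposition \ref{torus}, Theorem \ref{ThA} follows from the next statement.

\begin{Thm}\label{ThmA}
Let $X$ be a realization of $(T,W)$, and let $S$, $f$ and $\calf$ be as in Section 2. Then $\calf$ is saturated, and $f$ extends to an equivalence $B\calf\to X$. Moreover, $C_S(T)=T$, $\Aut_\calf(T)=W$, and each abelian subgroup of $S$ is $\calf$-conjugate into $T$.
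\end{Thm}

\begin{proof}
The last sentence was proved in Section 2. We prove the rest by induction on $|W|$. If $W=1$, then $X\simeq BT\pcom$. Otherwise, $(*)$ holds by Proposition \ref{abel} and the induction hypothesis, and $\calf$ is saturated by Proposition \ref{sat}.

The obstructions to extending the maps $f|_{BP}$ over the homotopy colimit in Theorem \ref{known}(e) lie in the groups $\lim^{j+1}\pi_j(\Map(BP,X)_f)$ \cite{Wo}. These vanish by Proposition \ref{sat} and Theorem \ref{known}(e). So $f$ extends to $g\colon B\calf\to X$.

Let $A\le T$ with $A\nleq Z$. After conjugating, we may assume that $(A,1)$ is standard. By Lemmas \ref{lifts}(a) and \ref{sylow}, the centralizer of each conjugate of $A$ embeds in $C_S(A)$, so $A$ is fully centralized. By Lemma \ref{lifts}(a), the saturated fusion systems $\calf_A^1$ and $C_\calf(A)$ agree on subgroups containing $A$. They are therefore equal, by Theorem \ref{known}(a). By Theorem \ref{known}(c,d), the cohomology rings of $X_A$ and of $\Map(BA,B\calf)_\incl$ map isomorphically onto the same subring of $H^*(BC_S(A))$. Hence $g$ induces an equivalence between these spaces, and Proposition \ref{compare} applies.
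\end{proof}

\section{Root groups in the Weyl group}

Call $\sigma\in\Aut(T)$ \emph{minimal} if it has order $p$ and $[T,\sigma]$ has rank $p-1$. We begin with a result which holds for all saturated fusion systems.

\begin{Prop}\label{closed}
Let $\calf$ be a saturated fusion system over $S$, with $T=S_0$ and $W=\Aut_\calf(T)$. Let $W^1\le W$ be generated by the minimal elements, and let $S^1\le S$ consist of the elements which act on $T$ through $W^1$. Then $S^1$ is strongly closed in $\calf$.
\end{Prop}

\begin{proof}
Assume not. By Theorem \ref{known}(a), there is an essential subgroup $E$ such that $G=\Aut_\calf(E)$ does not normalize $E\cap S^1$. Choose $E$ of maximal order, and let $M<G$ be the normalizer of $E\cap S^1$. Since $W^1\trianglelefteq W$, we have $T\nleq E$. By maximality, $M$ contains each element of $G$ which extends to a larger subgroup. So by the extension axiom, $M/\Inn(E)$ is strongly $p$-embedded in $\Out_\calf(E)$. Note that $G$ is locally finite.

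\step{Step 1} Set $A=E\cap T$. Then $N_T(E)>A$, since $E<ET$. For $t\in N_T(E)\smallsetminus A$, the automorphism $c_t\in M$ is not inner, and acts trivially on $A$ and on $E/A$. For $g\in G\smallsetminus M$, set $K(t,g)=\gen{c_t,gc_tg^{-1}}$. This group is not contained in $M$. Call $(t,g)$ \emph{admissible} if $t^p\in A$ and $g\in K(t,g)$.

If $t^p\in A$, then each subgroup of $G$ which contains $c_t$ and is not contained in $M$ contains some $g$ with $(t,g)$ admissible. To see this, choose $g'$ in that subgroup, outside $M$, with $|K(t,g')|$ minimal, and take any $g\in K(t,g')\smallsetminus M$.

Fix an admissible pair, and set
\[ K=K(t,g),\quad B=g(A),\quad D=A\cap B,\quad \bar A=A/D,\quad\bar B=B/D. \]
The subgroups $A$ and $B$ are abelian and normal in $E$, and contain $E_0$. So $V=AB/D=\bar A\oplus\bar B$ is a finite abelian group. The group $K$ acts trivially on $D$ and on $E/AB$. It suffices to show that $B\le S^1$, since then $K\le M$, a contradiction.

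Set $U=\{s\in T\mid[s,B]\le A\}/A$. Each $s\in U$ defines a homomorphism $\phi_s\colon\bar B\to\bar A$ by $b\mapsto[s,b]$. The map $s\mapsto\phi_s$ is additive and $E$-equivariant, and $C_U(E)=N_T(E)/A$. We have
\[ [V,K]=\phi_t(\bar B)\oplus g\phi_t(\bar B). \]
Since $g\in K$ acts trivially on $V/[V,K]$ and sends $\bar A$ to $\bar B$, it follows that $V=[V,K]$. Hence $\phi_t$ is bijective. Since $p\phi_t=0$, $\bar A$ and $\bar B$ are $\F_p$-vector spaces, of the same dimension $k$. Choose the admissible pair with $k$ minimal. We may assume $k>0$.

\step{Step 2} We claim that $\phi_s$ is bijective for each $s\in N_T(E)/A$ of order $p$. Choose an admissible pair $(s,g_1)$ with $g_1\in K(s,g)$. Then
\[ Ag_1(A)/D\le\bar A+[V,K(s,g)]=\bar A\oplus g\phi_s(\bar B). \]
By the minimality of $k$, $\phi_s$ has rank $k$, as claimed.

Fix $0\ne b_0\in C_{\bar B}(E)$. The map $s\mapsto\phi_s(b_0)$ from $U$ to $\bar A$ is $E$-equivariant and is injective on $C_U(E)$. Since $E$ acts through a finite $p$-group, it is injective. Thus $U$ is a subspace of $\Hom(\bar B,\bar A)$ of dimension at most $k$, and $C_{T/D}(\bar B)=\bar A$.

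\step{Step 3} Since $C_{T/D}(\bar B)$ is finite, $T/D$ is a sum of isotypical subtori $T_\chi$, indexed by the nonzero $\chi\in\Hom(\bar B,\F_p)$ up to scalars. An element $b$ acts on $T_\chi$ as $\tau^{\chi(b)}$, where $\tau^p=1$ and $\tau-1$ is surjective. Let $C_\chi\le\bar A$ be the kernel of $\tau-1$. Then $T_\chi$ has rank $(p-1)\dim C_\chi$. For $c\in C_\chi$, a solution of $(\tau-1)s=c$ shows that the map $b\mapsto\chi(b)c$ lies in $U$.

Since $\phi_t$ is injective, $\bar B$ acts faithfully on $T/D$. So there is a basis $\chi_1,\dots,\chi_k$ of $\Hom(\bar B,\F_p)$ with all $C_{\chi_j}\ne0$. Since $\dim U\le k$, each $C_{\chi_j}$ is spanned by one element $c_j$, and the maps $\chi_jc_j$ form a basis of $U$. Since $U$ contains a bijection, the $c_j$ form a basis of $\bar A$. Thus $U$ is the space of diagonal matrices. Its elements of rank one are multiples of the $\chi_jc_j$, so $T_\chi=0$ for all other $\chi$.

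Let $b_1,\dots,b_k\in B$ represent the basis dual to the $\chi_j$. Each $b_j$ centralizes $D$, and $[T/D,b_j]=T_{\chi_j}$ has rank $p-1$. So $b_j$ acts on $T$ as a minimal element, and $B\le S^1$.
\end{proof}

The argument for the next lemma is that of Oliver and Ruiz \cite[\S2]{OR}, specialized to our situation.

\begin{Lem}\label{root}
If $(T,W)$ has a realization, then each minimal $\sigma\in W$ lies in a root group contained in $W$.
\end{Lem}

\begin{proof}
By Proposition \ref{abel}, we may replace $W$ by the pointwise stabilizer of $C_T(\sigma)$. Then $Z=C_T(\sigma)$, and $W$ embeds in $GL_{p-1}(\Q_p)$. So we can take $S/T=\gen\sigma$. Let $\calf$ be as in Theorem \ref{ThmA}. Since $T$ is not strongly closed, there is an essential subgroup $E\ne T$.

Any such $E$ is nonabelian, since abelian subgroups are conjugate into $T$. Hence $A=E\cap T$ has index $p$ in $E$, and $Z(E)=Z$. The group $\Aut_\calf(E)$ does not normalize $A$, since otherwise $N_T(E)/A$ would lie in $O_p(\Out_\calf(E))=1$. So $E$ has two abelian subgroups of index $p$, and $E/Z\cong C_p\times C_p$.

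Since $\Aut_\calf(E)$ centralizes $Z$, $\Out_\calf(E)$ acts faithfully on $E/Z$. It contains a transvection induced by $N_T(E)$, and does not fix the line $A/Z$. It therefore contains $SL_2(p)$. Choose $\delta\in\Aut_\calf(E)$ which normalizes $A$ and has order $p-1$ on $E/A$. Then $\delta$ normalizes $\Aut_S(E)$, so it extends to $N_S(E)$. By the previous paragraph, $N_S(E)$ is not conjugate into any essential subgroup. So $\delta$ extends to $S$.

Let $w\in W$ be the $p'$-part of the resulting automorphism of $T$. It normalizes $\gen\sigma$, and acts on it with order $p-1$. The $p'$-element $w^{p-1}$ centralizes both $\sigma$ and $C_T(\sigma)$, and hence is trivial. Thus $\gen{\sigma,w}$ is a root group.
\end{proof}

\begin{Thm}\label{necessary}
If $(T,W)$ has a realization, then it satisfies the condition in Theorem \ref{ThB}(2).
\end{Thm}

\begin{proof}
By Proposition \ref{abel}, it suffices to treat $A=1$. By Theorem \ref{ThmA}, every element of $S$ is conjugate into $T$, so $S^1=S$ in Proposition \ref{closed}. Thus $W^1$ has index prime to $p$, and Lemma \ref{root} finishes the proof.
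\end{proof}

\section{The proof of Theorem B}

Root groups have no nontrivial quotients of $p$-power order. We use this repeatedly in the next proof.

\begin{Prop}\label{structure}
If $(T,W)$ satisfies the condition in Theorem \ref{ThB}(2), then it satisfies the one in (3).
\end{Prop}

\begin{proof}
Let $W^0\trianglelefteq W$ be generated by the root groups, and set $V=\Q\otimes\Hom(\Z/p^\infty,T)$. For a root group $R$, the module $[V,R]$ is irreducible. So in a decomposition of $V$ into irreducible $W^0$-modules, $R$ acts nontrivially on exactly one summand. Hence $W^0=W_1\times\dots\times W_m$, where each $W_i$ is generated by root groups and acts irreducibly on $[V,W_i]$. The factors are permuted by $W$. If $p^2\mid|W_i|$, then by Proposition \ref{linear}, $W_i$ is $\Sigma_k$, $G(l,l,k)$, or the Weyl group of an exceptional compact Lie group $G$ with $p$-torsion.

In the last case, $G$ can be chosen with discrete torus $T_i=[T,W_i]$. By \cite{Bo}, it has an elementary abelian $p$-subgroup which lies in no torus. A minimal such subgroup is conjugate to $A\times\gen x$, where $A\le T_i$ and $x\notin C_G(A)^0$. The group $\pi_0(C_G(A))$ is a quotient of $(W_i)_A$, and is a $p$-group \cite[Proposition A.4]{JMO}. It is nontrivial, and all root groups map trivially to it. This contradicts (2), so this case does not occur.

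If $W_i=G(l,l,k)$ with $l\ge2$, then its diagonal subgroup, of order prime to $p$, splits $T_i$ as $(\Z/p^\infty)^k$, and $C_{T_i}(W_i)=1$. If $W_i=\Sigma_k$ with $k\ge2p$, let $\tilde T_i$ be the discrete torus of $SU(k)$. The coroots define a surjection $\tilde T_i\to T_i$, whose kernel is finite and fixed by $W_i$. In all other cases, set $\tilde T_i=T_i$. It remains to show that the kernel $A$ of $\prod\tilde T_i\to T$ is trivial.

We use additive notation. For $a=(a_i)\in A$, the map $w\mapsto(w-1)a_i$ is a homomorphism from $W_i$ to the $p$-group $A\cap\tilde T_i$, and so is trivial. Thus $W^0$ fixes $A$. Suppose $a$ has order $p$. We claim that $a_i=(x_i-1)y_i$ for some $x_i\in W_i$ and $y_i\in\tilde T_i$. For $G(l,l,k)$, we have $a_i=0$. For $\Sigma_k$, $a_i$ is a scalar matrix $\zeta I$, and we take $y_i=\mathrm{diag}(1,\zeta,\dots,\zeta^{k-1})$ and a suitable $k$-cycle $x_i$. If $W_i$ has a Sylow subgroup $\gen\sigma$ of order $p$, then the transfer $H_0(W_i;T_i)\to H_0(\gen\sigma;T_i)$ sends the class of $a_i$ to a unit multiple of the class of $a_i$. Since $H_0(W_i;T_i)=0$, this shows that $a_i\in(\sigma-1)T_i$.

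Set $\tilde y=(y_i)$, and let $y\in T$ be its image. Then $w\mapsto(w-1)\tilde y$ is a homomorphism $W^0_{\gen y}\to A$, whose image contains $a$. Each root group in $W_{\gen y}$ lies in its kernel. This again contradicts (2).
\end{proof}

We now realize the factors of type (iii). The construction is a pushout, in the spirit of Aguad\'e's \cite{Ag}.

\begin{Prop}\label{pushout}
Assume that $p^2\nmid|W|$ and that $W$ contains a root group $R$. Then $(T,W)$ has a realization. These realizations can be chosen so that each isomorphism of pairs is induced by a homotopy equivalence.
\end{Prop}

\begin{proof}
\step{Step 1} Let $\sigma\in R$ have order $p$, and set $T_\sigma=[T,\sigma]$ and $Z_\sigma=C_T(\sigma)$. Then $T=T_\sigma Z_\sigma$ and $|T_\sigma\cap Z_\sigma|=p$. The dual of $T_\sigma$ is free of rank one over $\Z_p[\zeta]$, where $\zeta$ is a primitive $p$th root of unity. Since $R$ fixes $C_{T_\sigma}(\sigma)$, this dual has a generator fixed by a complement to $\gen\sigma$ in $R$. So the $R$-module $T_\sigma$ is unique up to isomorphism, and we identify it with the discrete torus of $SU(p)$. We embed $R\le\Sigma_p$ in $SU(p)$ by multiplying each permutation matrix by its sign.

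An element of $W$ which centralizes $\sigma$ and $Z_\sigma$ acts on $T_\sigma$ as a root of unity congruent to $1$ modulo $1-\zeta$, and so lies in $\gen\sigma$. Hence $R$ is the centralizer of $Z_\sigma$ in $N_W(\gen\sigma)$. Since $R$ has trivial center and no outer automorphisms, $N_W(\gen\sigma)=R\times\Delta$, where $\Delta$ has order prime to $p$ and acts on $T_\sigma$ by scalars.

Let $Q=\gen{\sigma,\mathrm{diag}(1,\zeta,\dots,\zeta^{p-1})}$, an extraspecial group of order $p^3$. Set
\[ \Gamma_2=N_{SU(p)}(Q),\qquad\Gamma_1=\Gamma_2\cap(T_\sigma\rtimes R). \]
Then $\Gamma_2/Q\cong SL_2(p)$, and $\Gamma_1$ has index $p+1$ in $\Gamma_2$. The matrices in these groups have entries in $\Q(\mu_{p^\infty})$. So its Galois group $\Z_p^\times$ acts on them, compatibly with the scalar action on $T_\sigma$. In particular, $\Delta$ acts on them. Set $N_j=(\Gamma_j\circ Z_\sigma)\rtimes\Delta$, where the central product is taken over $T_\sigma\cap Z_\sigma$. Let $X$ be the $p$-completed homotopy pushout of
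\begin{equation}\label{e:push}
B(T\rtimes W)\longleftarrow BN_1\longrightarrow BN_2.
\end{equation}
The choices made are unique up to the actions of $W$ and of $\Z_p^\times$. So an isomorphism of pairs, after composition with an element of the target Weyl group, induces an isomorphism of diagrams.

\step{Step 2} It remains to compute $H^*(X)$. Write $h(W)=H^*(B(T\rtimes W))$, and let $U$ be the cokernel of the injection $H^*(B(\Gamma_2\circ Z_\sigma))\to H^*(B(\Gamma_1\circ Z_\sigma))$. By the Mayer--Vietoris sequence, it suffices to show that the map
\[ \Phi_W\colon h(W)\longrightarrow H_T^W\oplus U^\Delta \]
defined by restriction is an isomorphism. Since $p^2\nmid|W|$, the description of cohomology by stable elements gives
\begin{equation}\label{e:stable}
h(W)=\{x\in h(R\times\Delta)\mid\res_T(x)\in H_T^W\}.
\end{equation}

Let $\Sigma_p$ act on $T$, trivially on $Z_\sigma$. Then $T$ is the discrete torus of a compact Lie group $G$ with Weyl group $\Sigma_p$: the product of $SU(p)$ or $U(p)$ with a torus. For $W=\Sigma_p$, the pushout \eqref{e:push} is mod $p$ equivalent to $BG$, by the normalizer decompositions of $BSU(p)$ and $BU(p)$ \cite{BCGLS}. Since $H^*(BG)=H_T^{\Sigma_p}$, the map $\Phi_{\Sigma_p}$ is an isomorphism.

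By \eqref{e:stable}, $\res_T$ has the same kernel on $h(R)$ as on $h(\Sigma_p)$, and this kernel maps isomorphically to $U$. By the double coset formula, $H_T^R=H_T^{\Sigma_p}+\tr_1^R(H_T)$. Both summands lie in the image of $h(R)$. Hence $\Phi_R$ is an isomorphism. Taking $\Delta$-invariants shows that $\Phi_{R\times\Delta}$ is an isomorphism, and then $\Phi_W$ is one by \eqref{e:stable}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{ThB}}]
A space with cohomology $H$ is $p$-good, since $H^1=0$. So $(1)\Rightarrow(2)$ by Proposition \ref{torus} and Theorem \ref{necessary}. Proposition \ref{structure} gives $(2)\Rightarrow(3)$.

Assume (3). Each $(T_i,W_i)$ has a realization $X_i$, and isomorphisms between these pairs are induced by equivalences. For type (iii), this is Proposition \ref{pushout}. For types (i) and (ii), we use the classifying spaces of the corresponding $p$-compact groups \cite{No}, \cite[Theorem 1.1]{AGMV}.

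Set $W^0=\prod W_i$ and $T'=\prod T_i$, and let $T_0$ be the identity component of $C_T(W^0)$. The surjection $\tilde T=T_0\times T'\to T$ has a finite kernel $A$, which is fixed by $W^0$ and projects injectively to $T_0$. The space $\tilde X=(BT_0)\pcom\times\prod X_i$ is a realization of $(\tilde T,W^0)$. By Proposition \ref{abel}, it is equivalent to $\Map(BA,\tilde X)_\incl$, on which the group $BA$ acts. Let $X^0$ be the homotopy orbit space. It receives a map from $BT\pcom$, which is $W^0$-invariant up to homotopy. Both spaces fibre over $B(T/T')\pcom$, and on fibres this is the map $(BT')\pcom\to\prod X_i$.

Both Serre spectral sequences lie in even degrees, and so collapse. Hence $H^*(X^0)$ injects into $H_T^{W^0}$, and has associated graded $H_{T/T'}\otimes H_{T'}^{W^0}$. The associated graded of $H_T^{W^0}$ is contained in this, so $H^*(X^0)=H_T^{W^0}$.

Each $w\in W$ acts on $\tilde T$, preserving $A$ and permuting the pairs $(T_i,W_i)$. It is therefore induced by a self equivalence of $\tilde X$, and hence by one of $X^0$. The group of homotopy classes of self equivalences of $X^0$ is profinite, and those which act trivially on cohomology form a pro-$p$ subgroup. By the Schur--Zassenhaus theorem, the action of the $p'$-group $\Gamma=W/W^0$ on $H^*(X^0)$ lifts to an action up to homotopy. By \cite{Co}, since $X^0$ is simply connected and $p$-complete, this can be replaced by an actual action on an equivalent space. Then $H^*(X^0_{h\Gamma})\cong H_T^W$, which proves (1).
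\end{proof}

\appendix
\section{Linear groups generated by root groups}

The method used here, bounding the dimension by the number of conjugates needed to generate a group, is that of Guralnick and Saxl \cite{GS}. A related classification in characteristic $p$ is due to Craven \cite{Cr}.

\begin{Prop}\label{linear}
Let $V$ be a $\Q_p$-vector space of dimension $d$. Let $W\le GL(V)$ be finite and irreducible, and generated by subgroups $R\cong AGL_1(p)$ with $\dim[V,R]=p-1$. If $p^2\mid|W|$, then $W$ is one of the following reflection groups: $\Sigma_k$, or $G(l,l,k)$ with $2\le l\mid p-1$, where $k\ge2p$; the Weyl group of $F_4$, $E_6$, $E_7$ or $E_8$, with $p=3$; or the Weyl group of $E_8$, with $p=5$.
\end{Prop}

\begin{proof}
If $p=3$, then each $R\cong\Sigma_3$ is generated by reflections, and the result can be read off from the list of $p$-adic reflection groups in \cite{CE}. So assume $p\ge5$. Let $R$ range over all subgroups as in the statement, and let $\sigma\in R$ have order $p$. Each nontrivial $p$th root of unity is a simple eigenvalue of $\sigma$. So $\sigma$ is not a $p$th power, and a Sylow $p$-subgroup of $W$ is not cyclic. Thus $W$ contains $C_p\times C_p$, and
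\begin{equation}\label{e:trace}
d\ge2(p-1),\qquad\tr(\sigma)=d-p\ge\tfrac38d.
\end{equation}

\step{Step 1} Let $W'$ be generated by the elements $\sigma$. Since $[V,R]=[V,\sigma]$ and $C_V(R)=C_V(\sigma)$, each $R$ preserves every $W'$-submodule. So $W'$ is irreducible. Each $R$ normalizes the division algebra $\mathrm{End}_{W'}(V)$, and fixes pointwise its nonzero module $C_V(\sigma)$. It therefore centralizes this algebra, which then embeds in $\mathrm{End}_R([V,R])=\Q_p$. Thus $W'$ is absolutely irreducible, and $|Z(W)|$ divides $p-1$. From now on, we extend scalars to $\overline\Q_p$.

\step{Step 2} Suppose $W$ is imprimitive. Some $\sigma$ moves a block, so the blocks are lines, and each $\sigma$ permutes them trivially or as a $p$-cycle. The transitive permutation group induced by $W'$ is generated by $p$-cycles, so it is primitive. It contains $A_d$ by Jordan's theorem, since $d\ge p+3$.

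The diagonal subgroup of $W$ has order prime to $p$. Otherwise, its Sylow $p$-subgroup would have $d$ distinct weights on the lines, and the Galois group of $\Q_p$ would permute them nontrivially while commuting with $A_d$. Hence $d\ge2p$. Each $R$ acts trivially on all but $p$ lines, and permutes suitable generators of those lines as $AGL_1(p)$.

Choose a conjugate $R'$ of $R$ whose $p$ lines include exactly one of those of $R$. After rescaling, both groups consist of permutation matrices. By Jordan's theorem, and since $R$ contains odd permutations, $\gen{R,R'}=\Sigma_{2p-1}$. So $W$ is generated by reflections which interchange two lines. Thus $W=G(l,l,d)$, and $l\mid p-1$ by \cite{CE}.

\step{Step 3} Now suppose $W$ is primitive. We first note that $\sigma$ cannot be a tensor product $\sigma_1\otimes\sigma_2$ with both factors of dimension greater than one. A repeated eigenvalue of one factor would force the other to be scalar, and then all eigenvalues of $\sigma$ would be repeated. If both factors have simple spectrum, then $e=d-p+1$ eigenvalues of $\sigma_1$ are inverse to eigenvalues of $\sigma_2$. This gives $e(e-1)$ independent eigenvectors of $\sigma$ with eigenvalue different from $1$. That is impossible, since $e\ge p-1$.

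By Clifford theory, a minimal noncentral normal subgroup $Y$ of $W$ is therefore irreducible. Suppose $Y$ is an $r$-group. Then $r\ne p$, and $Y/Z(Y)$ is elementary abelian of order $d^2$. Its elements index a basis of $\mathrm{End}(V)$ which $\sigma$ permutes up to scalars, so $|\tr(\sigma)|^2\le|C_{Y/Z(Y)}(\sigma)|$. The index of this centralizer is a nontrivial prime power congruent to $1$ modulo $p$, and so is at least $8$. This contradicts \eqref{e:trace}.

So $Y$ is a central product of quasisimple groups, permuted transitively by $W$. If $\sigma$ moved a factor, we would have $|\tr(\sigma)|\le d/2^{p-1}$. So $\sigma$ preserves the tensor decomposition, and there is only one factor. Set $L=Y/Z(Y)$. Then $W/Z(W)\le\Aut(L)$, and $\Aut(L)$ contains $C_p\times C_p$.

\step{Step 4} Let $z\in R$ be an involution, so that $\dim[V,z]=(p-1)/2$. Let $\alpha$ be the least number of conjugates of its image in $\Aut(L)$ which generate a group containing $L$. Since $Y$ is irreducible,
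\begin{equation}\label{e:alpha}
2d\le\alpha(p-1).
\end{equation}

If $L$ is sporadic, then $\alpha\le4$, except for the Fischer groups, where $\alpha\le6$ \cite{RZ}. So $d=2(p-1)$, or $L$ is a Fischer group and $d\le3(p-1)$. By \cite{Atlas}, neither occurs when $p^2\mid|L|$.

If $L=A_k$, then $k\ge2p\ge10$. Since $z$ inverts $\sigma$, it is not a transposition, and so $\alpha\le k/2$ \cite[Lemma 6.1]{GS}. Thus $d\le k(k-2)/8$. Apart from the standard representation, the nontrivial irreducible representations of $A_k$ have degree at least $k(k-3)/2$. The faithful ones of its double cover have degree at least $2^{\lfloor(k-2)/2\rfloor}$. So $V$ is the standard representation, and $\sigma$ is a $p$-cycle. Each element of $R$ is a permutation times a scalar, and the scalar is $1$ since $R$ fixes $C_V(\sigma)$. Hence $W=\Sigma_k$.

Finally, let $L$ be of Lie type over a field of order $q=r^f$. Since $\Aut(L)$ contains $C_p\times C_p$, either $p=r$, or $p\mid f$, or $p$ divides the value at $q$ of a cyclotomic polynomial which occurs at least twice in the order formula for $L$ \cite[\S4.10]{GLS}. In the first row of the table below, this forces $q\ge p^2$ or $q\ge2^p$. In general it gives the second column. The third column follows from the Landazuri--Seitz bounds \cite[Table 5.3.A]{KL}, and the fourth from \cite[\S\S3--5]{GS}.
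\[
\renewcommand{\arraystretch}{1.15}
\begin{array}{l|c|c|c}
L&p-1\le&d\ge&\alpha\le\\\hline
PSL_2,\ {}^2B_2,\ {}^2G_2&(q-1)/6&(q-1)/2&5\\
PSL_3,\ PSU_3&q&q(q-1)&4\\
PSL_4,\ PSU_4&q&q^2&7\\
PSL_k\ (k\ge5)&q^{\lfloor k/2\rfloor}-1&q^{k-1}-1&k\\
PSU_k\ (k\ge5)&q^{\lfloor k/2\rfloor-1}&q^{k-2}&k\\
PSp_{2k}\ (q\text{ odd})&q^{\lfloor k/2\rfloor}-1&(q^k-1)/2&2k+1\\
PSp_{2k}\ (q\text{ even})&q^{\lfloor k/2\rfloor}&q^{k-1}(q^{k-1}-1)(q-1)/2&2k+1\\
P\Omega_k^\varepsilon\ (k\ge7)&q^{\lfloor k/4\rfloor}&q^{k-4}+1&k\\
G_2&q&3q&5\\
{}^3D_4&q^2+q&q^3(q^2-1)&7\\
{}^2F_4'&q^2&q^4&7\\
F_4&q^2+q&q^5&8\\
E_6^\pm,\ E_7,\ E_8&(q+1)^4&q^9(q^2-1)&11
\end{array}
\]
Among the exceptions listed in \cite{KL}, only $G_2(4)$, $F_4(2)$ and $\Omega_8^+(2)$ have $C_p\times C_p$ in their automorphism group for some $p\ge5$. The table is valid for the first two. In each row, the bounds and the inequality $p-1\ge4$ contradict \eqref{e:alpha}.

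This leaves $L=\Omega_8^+(2)$, with $p=5$ and $d\le16$. By \cite{Atlas}, $d=8$ and $Y=W(E_8)'$, whose normalizer is generated by $W(E_8)$ and the scalars. An element of order $4$ in $R$ has trace $4$, so it lies in $W(E_8)$. It has determinant $-1$, and hence $W=W(E_8)$.
\end{proof}

\end{document}
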